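\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{propn}[thm]{Proposition}
\newtheorem{assume}[thm]{Assumption}
\newtheorem{nota}[thm]{Notation}

\newcommand{\C}{\mathbf{C}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\Gr}{\operatorname{Gr}}
\newcommand{\ch}{\operatorname{ch}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\pf}{{\em Proof}.~~}
\newcommand{\eop}{~~$\Box$\medskip}

\begin{document}

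\title{The Cohomology Algebra of the Moduli of Higgs Bundles with Fixed Determinant}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

We describe the cohomology algebra of the moduli space of stable $SL_n$-Higgs bundles on a curve, for every rank and coprime degree, in terms of tautological algebras. The description yields a system of generators. It also shows that the topological mirror symmetry of Hausel and Thaddeus holds for graded algebras.

Let $C$ be a smooth projective complex curve of genus $g\geq 2$, with canonical bundle $K_C$. Let $n\geq 2$ and $d$ be coprime integers, and let $L$ be a line bundle of degree $d$. Write $M$ for the moduli space of stable Higgs bundles of rank $n$ with determinant $L$ and trace-free Higgs field. It is smooth of dimension $2N=(2g-2)(n^2-1)$. The group $\Gamma=\Pic^0(C)[n]$ acts on $M$ by tensor product.

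\begin{nota}\label{notation}
{\em
\begin{itemize}
\item[]
\item Singular cohomology is taken with complex coefficients.
\item Let $\cE$ be a vector bundle of rank $s$ on $V\times C$, and let $u$ be the sum of the K\"unneth components of $c_1(\cE)$ in $H^2(V)$ and $H^2(C)$. For $\alpha\in H^*(C)$, put
$$\psi_k(\alpha)=\int_C \alpha\cdot\big[\ch(\cE)\,e^{-u/s}\big]_{2k}\ \in H^*(V),$$
where $[\ ]_{2k}$ is the part of degree $2k$. On a moduli space, $\cE$ will be a universal bundle.
\item For $\gamma\in\Gamma$, the fixed locus of $\gamma$ is $M_\gamma$, and its complex codimension is $c_\gamma$. If $\gamma$ has order $m$, then $c_\gamma=(2g-2)n^2(1-1/m)$.
\item The Weil pairing attaches to $\gamma$ a character $\kappa=\kappa(\gamma)$ of $\Gamma$. A subscript $\kappa$ denotes the $\kappa$-isotypic part.
\item $P_0\subset P_1\subset\cdots$ is the perverse filtration of the Hitchin map, on $H^*(M)$ or on $H^*(M_\gamma)$.
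\end{itemize}
}
\end{nota}

On $M$ we have $u=c_1(\cE)$. So the $\psi_k(\alpha)$ are slant products of characteristic classes of the projective bundle of $\cE$, as in \cite{BR}, and they do not depend on the choice of $\cE$. By a theorem of Markman \cite{Ma}, those with $2\leq k\leq n$ generate the subalgebra
$$R=H^*(M)^\Gamma .$$
This is not all of $H^*(M)$; see \cite{Hi} for rank two, and \cite{CNS} in general. The problem is to find the multiplicative structure of the remaining summands $H^*(M)_\kappa$, $\kappa\neq 1$, which form the {\em variant} cohomology. Our main results are the next two theorems.

\begin{thm}\label{main}
Let $R$ act on $H^*(M_\gamma)$ by restriction and cup product. For each $\gamma\neq 0$ there is an isomorphism of $R$-modules
$$\Phi_\gamma: H^*(M_\gamma)_\kappa\longrightarrow H^{*+c_\gamma}(M)_\kappa ,$$
which carries $P_i$ onto $P_{i+c_\gamma/2}$. The product of any two variant classes is zero. Thus $H^*(M)$ is isomorphic, as a graded algebra, to the split square-zero extension
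$$R\ \oplus\ \bigoplus_{\gamma\neq 0}H^{*-c_\gamma}(M_\gamma)_{\kappa(\gamma)} .$$
\end{thm}

If $\gamma$ has order $m$, it defines a cyclic \'etale cover $\pi:C'\to C$ of degree $m$. Put $r=n/m$. Then $M_\gamma$ embeds in the moduli space of Higgs bundles of rank $r$ on $C'$ (see Section 3). It therefore carries classes $\psi'_k(\beta)$, $\beta\in H^*(C')$, defined as in Notation \ref{notation}. Choose a basis $B_\gamma$ of $\ker(\pi_*:H^1(C')\to H^1(C))$ consisting of eigenvectors for the Galois group.

\begin{thm}\label{gens}
The algebra $H^*(M)$ is generated by the classes $\psi_k(\alpha)$ $(2\leq k\leq n)$ and the classes $\Phi_\gamma(x)$ $(\gamma\neq 0)$, where $x$ runs over those products of distinct classes
$$\psi'_k(\beta)\qquad (1\leq k\leq r,\ \beta\in B_\gamma)$$
which lie in $H^*(M_\gamma)_\kappa$. For $\gamma\neq0$, the $\kappa$-part of the space of indecomposables of $H^*(M)$ is $H^{*-c_\gamma}(M_\gamma)_\kappa\otimes_R\C$.
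\end{thm}

These theorems reduce the structure of $H^*(M)$ to the relations among tautological classes of $GL_r$-Higgs bundles on $C$ and its cyclic covers. We do not determine those relations here.

Let us compare the theorems with earlier work. Hausel and Thaddeus \cite{HT} conjectured that the Hodge numbers of $M$ are the stringy Hodge numbers of the $PGL_n$ moduli space, and Groechenig, Wyss and Ziegler \cite{GWZ} proved this. The closest result to ours is that of Maulik and Shen \cite{MS1}. Building on the work of Ng\^o \cite{Ngo}, they constructed an isomorphism of filtered vector spaces between $H^*(M_\gamma)_\kappa$ and $H^{*+c_\gamma}(M)_\kappa$. These results are additive. The new point in Theorem \ref{main} is linearity over $R$; the vanishing of the other products is a matter of degrees. For prime $n$, the module structure can be read off from \cite{dCMS} and the $P=W$ theorem, since $\psi_2(1)$ is then the only generator of $R$ with a non-zero action. For composite $n$, to our knowledge, it was not known.

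The difficulty is the following. The support theorem controls morphisms and first extensions between the perverse summands of the Hitchin map, but most tautological classes act through higher extensions. We get around this by constructing a bracket on $H^*(M)$ under which $R$ is generated by classes of degree at most four. On the tautological part, the formula for the bracket is a form of the relations that Hausel, Mellit, Minets and Schiffmann \cite{HMMS} found using Hecke operators. We obtain it from the symplectic form on the moduli space of connections, so that it applies to the variant cohomology as well.

The proof uses the $P=W$ theorem. This is due to \cite{MS2} and \cite{HMMS} for $GL_n$, and \cite{dCMS} deduces from it the case of $SL_n$ with $n$ prime. For composite $n$ we rely on the recent preprint \cite{OA}; see also \cite{Su}.

To state the application to mirror symmetry, write $M^d$ for $M$, and let $e$ be another integer prime to $n$. The orbifold $[M^e/\Gamma]$ is the moduli space of $PGL_n$-Higgs bundles of degree $e$. It carries a natural gerbe $\tau$, and by \cite{HT} its orbifold cohomology twisted by $\tau^d$ is
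\begin{equation}\label{orb}
H^*_{\rm orb}([M^e/\Gamma],\tau^d)=\bigoplus_{\gamma\in\Gamma}H^{*-c_\gamma}(M^e_\gamma)_{\kappa(\gamma)^j},
\end{equation}
where $j$ is an integer prime to $n$ whose value will not matter. We give this space the twisted Chen--Ruan product \cite{Ru}.

\begin{cor}\label{mirror}
For all $d$ and $e$ prime to $n$, the graded algebras $H^*(M^d)$ and $H^*_{\rm orb}([M^e/\Gamma],\tau^d)$ are isomorphic.
\end{cor}

The paper is arranged as follows. Section 2 proves a degeneration statement, which is used in Section 3 to construct the bracket. Section 4 compares the actions of the classes of low degree on $M$ and on $M_\gamma$. The results stated above are proved in Section 5.

\section{Semiprojective Varieties}

This section is independent of Higgs bundles. A smooth quasi-projective variety $V$ with a $\C^*$-action is {\em semiprojective} if its fixed locus is projective and $\lim_{t\to0}t\cdot v$ exists for every $v\in V$. A section or cohomology class $s$ has weight $w$ if $t^*s=t^ws$.

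For a smooth variety $V$, let $b(V)$ be the sum of its Betti numbers, and put
$$\cH(V)=\bigoplus_{p,q}H^q(V,\Omega^p_V),$$
with algebraic coherent cohomology. With the exterior derivative $d$, this is the first page of the Hodge to de Rham spectral sequence. That sequence converges to $H^*(V)$, and we denote the resulting decreasing filtration by $F$.

The first lemma is standard; compare \cite{Te} and \cite{KP}.

\begin{lemma}\label{weights}
Let $V$ be semiprojective.
\begin{enumerate}
\item For any equivariant vector bundle $W$, the weights of $H^*(V,W)$ are bounded below.
\item The weights of $\cH(V)$ are non-negative. Its weight zero part $\cH(V)_0$ is killed by $d$, maps isomorphically onto the cohomology of $(\cH(V),d)$, and is naturally isomorphic to $\Gr_FH^*(V)$.
\end{enumerate}
\end{lemma}

\pf Filter $V$ by open unions of attracting strata. Consider the stratum of a fixed component $Z$. Along $Z$, let $T_+$ be the normal bundle of $Z$ in the stratum, and $T_-$ the normal bundle of the stratum in $V$. Both $T_+^*$ and $T_-$ have positive weights. Filter the local cohomology of $W$ along the stratum by order of pole, and then by powers of the ideal of $Z$. This shows that, in each weight, its dimension is at most that of
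$$H^*\big(Z,\ W|_Z\otimes\det T_-\otimes\Sym T_-\otimes\Sym T_+^*\big).$$
Assertion (1) follows. For $W=\bigoplus_p\Omega^p_V$, the bundle displayed has non-negative weights, and its weight zero part is $\bigoplus_p\Omega_Z^p$. Hence $\dim\cH(V)_0\leq\sum_Zb(Z)=b(V)$.

By Cartan's formula for the Euler vector field, $d$ is exact in every non-zero weight. Its cohomology is the second page of the spectral sequence, and so has dimension at least $b(V)$. This forces (2).\eop

Let $H=\bigoplus_jH_j$ be a vector space, possibly of infinite dimension, with finitely many non-zero graded pieces. Call an operator $e$ of degree $2$ {\em Lefschetz} if $e^j:H_{-j}\to H_j$ is bijective for all $j\geq0$. Then $e$ and the grading extend uniquely to an action of $\mathfrak{sl}_2$. We call the lowering operator $f$ the {\em partner} of $e$. A graded map which intertwines two Lefschetz operators also intertwines their partners.

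\begin{lemma}\label{sl2}
Let $e$ be Lefschetz, with partner $f$.
\begin{enumerate}
\item If $D$ has degree $1$ and $[e,D]=0$, then $D$ is conjugate to $\pm[f,D]$.
\item If $D$ has degree $-1$ and $[e,[e,D]]=0$, then $D$ is conjugate to $\pm[e,D]$.
\item Suppose $H$ has a finite filtration by graded $e$-stable subspaces, and $e$ is Lefschetz on the successive quotients. Then $f$ preserves the filtration, and induces the partner of $e$ on each quotient.
\end{enumerate}
\end{lemma}

\pf In (1) and (2), a non-zero $D$ generates the two-dimensional representation under the adjoint action. So we may conjugate by $\exp(e)\exp(-f)\exp(e)$. In (3), $e$ is Lefschetz on each step of the filtration, and the inclusions and projections intertwine the partners.\eop

\begin{assume}\label{family}
{\em The variety $\cX$ is semiprojective, and $\lambda:\cX\to\C$ is a smooth function of weight $1$, with fibres $X=\lambda^{-1}(0)$ and $Y=\lambda^{-1}(1)$. The variety $X$ has a symplectic form $\sigma$ of weight $1$, and a projective Lagrangian fibration onto an affine space. If $\rho\in H^1(X,T_X)$ is the Kodaira--Spencer class of the family, then $\omega=\iota_\rho\sigma\in H^1(X,\Omega^1_X)$ is a non-zero multiple of the class of an ample line bundle.}
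\end{assume}

Under this assumption, the restriction maps from $H^*(\cX)$ to $H^*(X)$ and to $H^*(Y)$ are isomorphisms (\cite{HRV}, Section 1.3). The method of computing coherent cohomology on $Y$ by degenerating to $X$ occurs, for the structure sheaf, in \cite{Ar} and \cite{FT}. We combine it with a theorem of Schnell \cite{Sc}, which proves a symmetry conjectured by Shen and Yin \cite{SY}.

\begin{propn}\label{degen}
Under Assumption \ref{family}, the Hodge to de Rham spectral sequence of $Y$ degenerates at the first page. Thus $\cH(Y)=\Gr_FH^*(Y)$ as algebras.
\end{propn}

\pf It is enough to show that $\dim\cH(Y)\leq b(X)$. In this proof, put $H=\cH(X)$ and $\dim X=2N$.

Apply Saito's decomposition theorem \cite{Sa} to the Lagrangian fibration. It splits the Hodge to de Rham spectral sequence of $X$ according to perverse degree. So $H=\bigoplus_{i=0}^{2N}H_i$, compatibly with the bigrading $(p,q)$, and $dH_i\subset H_i$. Say that an operator $A$ has {\em order} $s$ if it maps each $H_i$ into $\bigoplus_{j\leq i+s}H_j$. Write $\bar A$ for the sum of its components $H_i\to H_{i+s}$. We use two facts.
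\begin{itemize}
\item Multiplication by $\omega$ has order $2$, and $\bar\omega$ is Lefschetz for the grading $i-N$. This is the relative hard Lefschetz theorem \cite{Sa}.
\item Multiplication by $\sigma$ has order $1$, and $\bar\sigma$ is Lefschetz for the grading $p-N$. This is the symplectic relative hard Lefschetz theorem (\cite{Sc}, Section 1.2).
\end{itemize}
The second fact is proved analytically in \cite{Sc}. We need it only for the higher direct images of the $\Omega_X^p$. These are coherent, so it holds for the algebraic sheaves, and hence for their sections over the affine base.

Let $\Lambda$ be the partner of $\sigma$; it is contraction with the Poisson bivector. Apply Lemma \ref{sl2}(3) to the filtration by $2i-p$. We find that $\Lambda$ has order $-1$, and that $\bar\Lambda$ is the partner of $\bar\sigma$. Put
$$\delta=[\Lambda,d],\qquad \ell=[\omega,\delta].$$
These operators have orders $-1$ and $1$. Since $[\omega,d]=0$ and $[\omega,\Lambda]=\pm\iota_\rho$, we have $\ell=\pm[\iota_\rho,d]$. So $\ell$ is, up to sign, the Lie derivative along $\rho$, which is a derivation of weight $-1$. It follows that $[\omega,\ell]$ is multiplication by $\pm\ell(\omega)$. This class has weight $-1$, and so vanishes by Lemma \ref{weights}.

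We now have $[\bar\sigma,d]=0$ and $[\bar\omega,[\bar\omega,\bar\delta]]=0$. By Lemma \ref{sl2}, $d$ is conjugate to $\pm\bar\delta$, and $\bar\delta$ is conjugate to $\pm\bar\ell$. By Lemma \ref{weights}, the cohomology of $(H,\bar\ell)$ therefore has dimension $b(X)$.

Next, consider the graded $\C[\lambda]$-module $\mathbf H=\bigoplus H^q(\cX,\Omega^p_{\cX/\C})$, and the exact sequence
$$\mathbf H\xrightarrow{\ \lambda\ }\mathbf H\xrightarrow{\ {\rm res}\ }H\xrightarrow{\ \partial\ }\mathbf H\xrightarrow{\ \lambda\ }\mathbf H .$$
Modulo $\lambda^2$, the family is trivial on affine open sets, and is glued by a cocycle representing $\rho$. Hence the Bockstein operator ${\rm res}\circ\partial$ equals $\pm\ell$ in each bidegree. In particular $\ell^2=0$. As $\ell$ raises $q$ by one, filtering by $i-q$ shows that the cohomology of $(H,\ell)$ has dimension at most $b(X)$.

Let $\mathbf T\subset\mathbf H$ be the torsion submodule. The exact sequence gives
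$${\rm im}\,\ell\ \subset\ {\rm res}(\mathbf T)\ \subset\ {\rm res}(\mathbf H)\ \subset\ \ker\ell ,$$
so $\dim\mathbf H/(\lambda\mathbf H+\mathbf T)\leq b(X)$. By Lemma \ref{weights}(1), $\mathbf H/\mathbf T$ is bounded below. It is therefore free, of rank at most $b(X)$. Finally, $\lambda-1$ is injective on $\mathbf H$ and bijective on $\mathbf T$. So $\cH(Y)=\mathbf H/(\lambda-1)\mathbf H$ has dimension at most $b(X)$.\eop

\section{A Bracket on Cohomology}

From now on we fix $\gamma\neq0$, and use the associated notation $\kappa$, $m$, $r$ and $\pi:C'\to C$.

We first recall the structure of $M_\gamma$ (\cite{HT}, Section 7; \cite{MS1}, Section 1). Let $M'$ be the moduli space of all stable Higgs bundles of rank $r$ and degree $d$ on $C'$. Those whose direct image has determinant $L$ and trace zero form a subvariety with $m$ components. The Galois group permutes the components simply transitively. The group $\Gamma$ permutes them transitively, with stabilizer $\ker\kappa$. The map $\pi_*$ identifies each component with $M_\gamma$, and we fix one such identification. In particular, $M_\gamma$ has a Lagrangian fibration onto an affine space, which is finite over its image in the Hitchin base of $M$. Put
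$$2N_\gamma=\dim M_\gamma,\qquad T=H^*(M_\gamma)^{\ker\kappa}.$$
The algebra $T$ contains $H^*(M_\gamma)_\kappa$ and the image of $R$. Since $\pi$ is \'etale, Riemann--Roch gives
\begin{equation}\label{restr}
\psi_k(\alpha)|_{M_\gamma}=\psi'_k(\pi^*\alpha).
\end{equation}

Let $\theta=\psi_2(1)$. By Markman's theorem, $\theta$ spans $H^2(M)^\Gamma$. So it is a non-zero multiple of an ample class.

\begin{lemma}\label{level}
The algebra $T$ is generated by the classes $\psi'_k(\beta)$, $1\leq k\leq r$. Each of $H^*(M)$ and $T$ has a second grading, which we call the level, with these properties:
\begin{enumerate}
\item It is multiplicative and $\Gamma$-stable, and $P_i$ is the sum of the pieces of level at most $i$.
\item The classes $\psi_k(\alpha)$ and $\psi'_k(\beta)$ have level $k$, and restriction $R\to T$ preserves the level.
\item Multiplication by $\theta$ is Lefschetz for the grading by level minus $N$ on $H^*(M)$, and by level minus $N_\gamma$ on $T$.
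\end{enumerate}
\end{lemma}

\pf The $P=W$ theorem for $SL_n$ says that $P_i=W_{2i}=W_{2i+1}$, where $W$ is the weight filtration of the corresponding character variety. Let $I^{p,q}$ be Deligne's splitting of the mixed Hodge structure of that variety. It is multiplicative and functorial. Take $\bigoplus_{p+q=2i}I^{p,q}$ as the piece of level $i$ of $H^*(M)$. By Shende \cite{Sh}, $\psi_k(\alpha)\in I^{k,k}$.

Similarly, by \cite{Ma}, \cite{Sh} and \cite{MS2}, the algebra $H^*(M')$ is generated by the $\psi'_k(\beta)$ with $k\leq r$. It has a grading which splits $P$, and in which $\psi'_k(\beta)$ has level $k$.

Let $J=\Pic^0(C)$. Tensor product makes $M_\gamma\times T^*J$ an \'etale cover of $M'$ with group $\ker\kappa$, compatibly with the Hitchin maps. So $H^*(M')=T\otimes H^*(J)$ as filtered algebras. Thus $T$ is the quotient of $H^*(M')$ by the ideal generated by $H^1(J)$, which has level $1$, and $T$ inherits the grading. An element of $\Gamma$ acts on $M_\gamma\subset M'$ by a tensor product followed by a Galois automorphism. It therefore acts on $\psi'_k(\beta)$ through the Galois action on $\beta$, and preserves the level.

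The assertion about restriction follows from (\ref{restr}). Property (3) is the relative hard Lefschetz theorem.\eop

Let $\Lambda$ denote the partner of $\theta$, on $H^*(M)$ or on $T$. Define
$$\{x,y\}=\Lambda(xy)-\Lambda(x)\,y-x\,\Lambda(y).$$

\begin{propn}\label{bracket}
The bracket has the following properties.
\begin{enumerate}
\item On $H^*(M)$ and on $T$, the graded commutator $[[\Lambda,x],y]$ is multiplication by $\{x,y\}$.
\item The restriction map $R\to T$ preserves the bracket.
\item Under product and bracket, $R$ is generated by
\begin{equation}\label{low}
\theta,\qquad \psi_2(\alpha)\quad(\alpha\in H^1(C)),\qquad \psi_3(1).
\end{equation}
\end{enumerate}
\end{propn}

\pf We may assume that $L=\mathcal O(d\,x_0)$. Let $\cX$ be the moduli space of stable logarithmic $\lambda$-connections of rank $n$, with residue $-\lambda d/n$ times the identity at $x_0$, which induce the standard $\lambda$-connection on the determinant $L$. It is semiprojective and smooth over $\C$ (\cite{Si}; \cite{HT}, Section 6). Its fibre over $0$ is $M$, and its fibre $Y$ over $1$ is biholomorphic to the affine character variety. The group $\Gamma$ acts on the family.

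We check Assumption \ref{family}. Only the condition on $\rho$ is in question. Let $M_0\subset M$ be the moduli space of stable vector bundles. The $\lambda$-connections on such bundles form an open subset of $\cX$. This is the total space of a vector bundle on $M_0$, an extension of $\mathcal O$ by $\Omega^1_{M_0}$. If $\rho$ were zero, this extension would split. Then $Y$ would contain a copy of the projective variety $M_0$, which is impossible. So $\iota_\rho\sigma$ is a non-zero $\Gamma$-invariant class of weight zero in $H^1(M,\Omega^1)$. By Lemma \ref{weights}(2), the invariant classes of weight zero form a space of dimension at most $\dim H^2(M)^\Gamma=1$. It contains an ample class, as required.

The fixed locus $\cX^\gamma$, with fibres $M_\gamma$ and $Y^\gamma$, also satisfies the assumption. Indeed, $\rho$ is represented by $\gamma$-invariant vector fields. These are tangent to $M_\gamma$, and there they represent the Kodaira--Spencer class of $\cX^\gamma$.

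Identify $H^*(M)$ with $H^*(Y)$ through $H^*(\cX)$, and do the same for the fixed loci. These identifications respect products, restriction, the action of $\Gamma$ and the classes $\psi_k(\alpha)$.

Let $\fg$ be the bundle of trace-free endomorphisms of a universal bundle on $Y\times C$. It has a connection along $C$, without pole, because the residue is scalar. Let $\cD=[\fg\to\fg\otimes K_C]$ be its de Rham complex along $C$. By stability, the direct image of $\cD$ on $Y$ is $T_Y[-1]$. Poincar\'e duality and the trace form give a non-degenerate $\Gamma$-invariant $2$-form $\sigma_Y$ on $Y$. By Proposition \ref{degen}, this form is closed and its class is non-zero. We scale it so that its class is $\theta$.

We have $\theta F^p\subset F^{p+2}$. Moreover $\theta^j:\Gr_F^{N-j}\to\Gr_F^{N+j}$ is bijective, because $\sigma_Y^j:\Omega^{N-j}\to\Omega^{N+j}$ is an isomorphism. By the uniqueness of the monodromy filtration of a nilpotent operator, these properties determine $F$. (Mellit \cite{Me} uses this remark for character varieties.) By Lemma \ref{level}(3), $F^p$ is therefore the sum of the pieces of level at least $p$. The same argument applies to the $\ker\kappa$-invariant cohomology of $Y^\gamma$. We obtain isomorphisms of algebras
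$$H^*(M)\cong\cH(Y),\qquad T\cong\cH(Y^\gamma)^{\ker\kappa},$$
which take level to form degree, and are compatible with restriction on $R$. Under them, $\theta$ becomes the symplectic form, and $\Lambda$ becomes contraction with the Poisson bivector $\Pi$.

Contraction with a bivector is an operator of second order on an exterior algebra. This proves (1). It also shows that $\{x,y\}$ is obtained by contracting one index of $x$ with one index of $y$, by means of $\Pi$.

For (2), write $T_Y|_{Y^\gamma}=T_{Y^\gamma}\oplus\cN$. The sum is orthogonal, and $\gamma$ has no non-zero fixed vector in $\cN$. Let $x,y\in\cH(Y)^\Gamma$. Along $Y^\gamma$, they have components $x_j,y_j\in H^*(Y^\gamma,\Omega^\bullet_{Y^\gamma}\otimes\bigwedge^j\cN^*)$. The pull-back of $\{x,y\}$ to $Y^\gamma$ is $\{x_0,y_0\}$ plus a contraction of $x_1$ with $y_1$. But $x_1=y_1=0$, by invariance under $\gamma$. This proves (2).

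For (3), we compute the bracket of tautological classes. Cover $Y\times C$ by affine open sets. On each of them, extend the connection along $C$ on the projective universal bundle to a full algebraic connection $\nabla_a$. Form the simplicial connection $\sum t_a\nabla_a$. Its curvature $\Theta$ lies in the ideal $I$ generated by $\Omega^1_Y$. Modulo $I^2$, it represents a class
$$A\in\mathbb H^1(Y\times C,\Omega^1_Y\otimes\cD)=H^0(Y,\Omega^1_Y\otimes T_Y).$$
This is the Kodaira--Spencer class of the universal family, so it is the identity, up to sign.

Let $f$ be an invariant polynomial of degree $k$ on $\mathfrak{sl}_n$. Let $\psi_f(\alpha)$ be the integral over $C$ of $\alpha$ times the characteristic class defined by $f$. It has level $k$. Since $f(\Theta)\in I^k$, its image in $\cH(Y)$ is $\int_C\alpha f(A)$, up to a non-zero constant depending on $k$. Write $f'$ for the gradient of $f$ with respect to the trace form. By the Leibniz rule, $\{\psi_{f_1}(\alpha),\psi_{f_2}(\beta)\}$ is a non-zero multiple of
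$$\int_{C\times C}\big\langle\, \alpha f_1'(A)\boxtimes\beta f_2'(A),\ \Pi(A\boxtimes A)\,\big\rangle .$$
Here $\Pi(A\boxtimes A)$ belongs to
$$\mathbb H^2(Y\times C\times C,\cD\boxtimes\cD)=H^0(Y,T_Y\otimes T_Y),$$
and equals $\pm\Pi$. The same group contains the Gysin image of the Casimir element of $\fg\otimes\fg$ under the diagonal of $C$. At each point of $Y$, the local system $\fg$ has cohomology only in degree one, so this Gysin image is the inverse of the Poincar\'e pairing on $H^1(C,\fg)$. It is therefore a non-zero constant multiple of $\Pi$. The projection formula now gives
$$\{\psi_{f_1}(\alpha),\psi_{f_2}(\beta)\}=c\,\psi_{\langle f_1',f_2'\rangle}(\alpha\beta),\qquad c\neq0 .$$

For the power sums $p_k(x)=\tr x^k$, with $p_1=0$, we have
$$\langle p_k',p_l'\rangle=kl\,\big(p_{k+l-2}-p_{k-1}p_{l-1}/n\big),$$
and $\psi_{p_k}$ is a non-zero multiple of $\psi_k$. Taking $k=l=2$ and $\alpha,\beta\in H^1(C)$, we obtain $\psi_2$ of the point class from the classes (\ref{low}). So we have all the $\psi_2(\alpha)$. Taking $l=3$ and $\beta=1$, we obtain $\psi_{k+1}(\alpha)$ modulo polynomials in classes $\psi_j$ with $j\leq k$. Induction on $k$ proves (3).\eop

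\section{Cohomology of Some Hitchin Fibres}

In this section we compare the actions of the classes (\ref{low}) on $M$ and on $M_\gamma$. Following \cite{MS1} and \cite{MS2}, we first allow the Higgs field to have poles, so that a support theorem is available, and then remove the poles by taking vanishing cycles.

Let $S\subset C$ consist of four points, and put $D=K_C(S)$. Define $M^D$ and $M^D_\gamma$ as before, with Higgs fields valued in $D$. They are smooth, and $M_\gamma^D$ again consists of direct images from $C'$. Let $h:M^D\to A^D$ be the Hitchin map, $h_\gamma$ its restriction to $M^D_\gamma$, and $A_\gamma$ the image of $h_\gamma$. Let $c$ be the codimension of $M^D_\gamma$, which is twice that of $A_\gamma$. Put
$$\cK=(Rh_*\C)_\kappa,\qquad \cK'=(Rh_{\gamma*}\C)_\kappa[-c].$$
The degree of $D$ is even and greater than $2g-2$. So the following result applies; see \cite{MS1}, Sections 2 and 3, which build on \cite{Ngo} and \cite{dC}.

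\begin{thm}[Maulik--Shen]\label{endo}
The complexes $\cK$ and $\cK'$ are isomorphic. Each is a direct sum of shifts of simple perverse sheaves whose support is exactly $A_\gamma$.
\end{thm}

We shall use only the existence of this isomorphism, and not its construction.

\begin{lemma}\label{nodal}
For general $a\in A_\gamma$, the spectral curve $X_a$ is integral and nodal. Its normalization $\nu:X'\to X_a$ is a smooth spectral curve of degree $r$ over $C'$.
\end{lemma}

\pf The curves $X_a$ are the images of those spectral curves over $C'$, with coefficients in $\bigoplus_{i=1}^rH^0(C',\pi^*D^i)$, whose first coefficient has trace zero. Translation by $H^0(C,D)$ does not change singularities, so we may drop the trace condition.

Near a point $z$ of the total space of $D$, the image is given by $f_1\cdots f_m=0$, with one monic polynomial $f_j$ for each sheet of $C'$. Since $\deg D\geq2g+1$, the $1$-jets of the coefficients of all the $f_j$ can be prescribed independently. Hence each of the conditions
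$$f_i=df_i=0,\qquad f_i=f_j=df_i\wedge df_j=0,\qquad f_i=f_j=f_k=0$$
at $z$, with distinct indices, has codimension at least three. As $z$ varies in a surface, a general curve satisfies none of them. Finally, $X'$ is connected because $\pi^*D$ is ample.\eop

Fix such a point $a$. Put $Z=h^{-1}(a)$, and let $p:X'\to C$ be the projection. The fibre $Z$ is projective and connected. It parametrizes the torsion-free sheaves of rank one on $X_a$ whose direct image on $C$ has determinant $L$.

\begin{lemma}\label{vanish}
The classes $\psi_2(\alpha)$, $\alpha\in H^1(C)$, and $\psi_3(1)$ restrict to zero on $Z$.
\end{lemma}

\pf Let $y_j,y_j'\in X'$ be the points over the $j$-th node, and let $x_j$ be their image in $C$. Let $B$ be the variety of line bundles on $X'$ whose direct image has determinant $L(\sum x_j)$. Let $\cL$ be a Poincar\'e bundle on $B\times X'$, normalized at a point of $X'$.

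Let $\Sigma$ be the fibre product over $B$ of the bundles of one-dimensional quotients of $\cL_{y_j}\oplus\cL_{y'_j}$, and let $\xi_j$ be the Chern classes of the universal quotients. Taking the kernel of the map from $\nu_*\cL$ to these quotients defines a morphism $\Sigma\to Z$. It is surjective, because at a node a torsion-free sheaf of rank one is isomorphic to $\mathcal O_{X_a}$ or to $\nu_*\mathcal O_{X'}$. The variety $\Sigma$ is smooth and projective, and $M^D$ is smooth. So a class on $M^D$ vanishes on $Z$ as soon as it vanishes on $\Sigma$ (\cite{De}, Section 8.2).

Write $c_1(\cL)$ as a multiple of the point class of $X'$, plus a class $\eta\in H^1(B)\otimes H^1(X')$. Then $c_1(\cL_y)=0$ for all $y$, and so $\xi_j^2=0$. Also $p_*\eta=0$, since the determinant is fixed. The family $\cE$ on $\Sigma\times C$ has
$$\ch(\cE)=\ch(p_*\cL)-\sum_j(1+\xi_j)[x_j].$$
By Riemann--Roch, this lies in $n+(H^0(\Sigma)\oplus H^2(\Sigma))\otimes H^2(C)$. The same holds after multiplication by $e^{-u/n}$, and the lemma follows.\eop

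The next lemma is a multiplicative form of Ng\^o's freeness argument \cite{Ngo}.

\begin{lemma}\label{cyclic}
The $H^*(Z)^\Gamma$-modules $H^*(Z)_\kappa$ and $H^*(Z^\gamma)_\kappa$ are generated by the lines $H^c(Z)_\kappa$ and $H^0(Z^\gamma)_\kappa$ respectively. These two lines have the same annihilator.
\end{lemma}

\pf The fixed locus $Z^\gamma$ consists of direct images of line bundles on $X'$. It is a torsor under the kernel of the norm map $\Pic(X')\to\Pic(C)$, and $\Gamma$ acts on it by translations. The map from $\Gamma$ to the component group of this kernel is dual to the inclusion $\ker p^*\subset\Gamma$ (see \cite{HP}), and $\gamma\in\ker p^*$. So $\Gamma$ is transitive on the components of $Z^\gamma$, and $\kappa$ is trivial on their stabilizer. If $Z_0$ is one component, it follows that $H^*(Z^\gamma)^\Gamma\cong H^*(Z_0)$. Moreover, $H^*(Z^\gamma)_\kappa$ is free of rank one over this algebra, with its generator in degree zero.

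The identity component of the kernel of the norm map on $\Pic(X_a)$ acts on $Z$, and its action commutes with $\Gamma$. It surjects onto the corresponding abelian variety for $X'$, with affine kernel. So it contains a compact real torus $G$ which acts transitively, with finite stabilizers, on each component of $Z^\gamma$. A basis of $H_1(G)$ gives anticommuting derivations $\iota_1,\ldots,\iota_s$ of degree $-1$ on $H^*(Z)$.

Let $w$ be a $\Gamma$-invariant ample class on $Z$. The scalar matrix $(\iota_i\iota_jw)$ is invertible, as one sees on the abelian variety $Z_0$. Hence there are classes $t_j\in H^1(Z)^\Gamma$ with $\iota_it_j=\delta_{ij}$. The operators $\iota_i$ and $t_j$ generate a Clifford algebra, and therefore
$$H^*(Z)=\textstyle\bigwedge[t_1,\ldots,t_s]\otimes Q,\qquad Q=\bigcap_i\ker\iota_i .$$
Here $Q$ is a $\Gamma$-stable subalgebra. The first factor restricts isomorphically onto $H^*(Z^\gamma)^\Gamma$, and the positive degree part of $Q$ restricts to zero.

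By Theorem \ref{endo}, $H^{*+c}(Z)_\kappa$ and $H^*(Z^\gamma)_\kappa$ have the same graded dimension. So $Q_\kappa$ is a line in degree $c$, and it is killed by the positive degree part of $Q^\Gamma$. Both annihilators are thus the ideal generated by that part.\eop

We now return to $M$. By Lemma \ref{level}, the three kinds of classes in (\ref{low}) induce operators of degrees $2$, $2$ and $3$ on $\Gr^P$.

\begin{propn}\label{lowlinear}
There are isomorphisms
$$\Gr^P_iH^j(M_\gamma)_\kappa\longrightarrow\Gr^P_{i+c_\gamma/2}H^{j+c_\gamma}(M)_\kappa$$
which commute with the operators induced by the classes (\ref{low}).
\end{propn}

\pf Choose decompositions $\cK=\bigoplus\cP_i[-i]$ and $\cK'=\bigoplus\cP'_i[-i]$, with $\cP_i$ and $\cP'_i$ perverse. Let $U\subset A_\gamma$ be a smooth dense open set on which Lemma \ref{nodal} holds, and on which all cohomology sheaves of $Rh_*\C$ and $Rh_{\gamma*}\C$ are local systems. Put $\cA=(Rh_*\C)^\Gamma|_U$. It acts on $\cK|_U$ and $\cK'|_U$ by cup product.

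By Theorem \ref{endo}, the cohomology sheaves of $\cK'|_U$ and $\cK|_U$ in degree $c$ are isomorphic local systems of rank one. Fix an isomorphism between them. By Lemma \ref{cyclic}, it extends uniquely to an isomorphism of all the cohomology sheaves which is linear over the cohomology sheaves of $\cA$. The $\cP_i$ and $\cP'_i$ are intermediate extensions from $U$, so we obtain isomorphisms $\phi:\cP'_i\to\cP_i$.

A class $x\in H^k(M^D)^\Gamma$ gives a morphism $\cK\to\cK[k]$, with components
$$x^{(s)}:\cP_i\longrightarrow\cP_{i+k-s}[s],\qquad s\geq0 ,$$
and similarly for $\cK'$. The morphism $x^{(0)}$ is determined by its restriction to $U$, where it is the fibrewise cup product. Hence $\phi$ commutes with $\theta^{(0)}$.

Now let $x$ be $\psi_2(\alpha)$ with $\alpha\in H^1(C)$, or $\psi_3(1)$; thus $k=3$ or $4$. By Lemma \ref{vanish}, $x^{(0)}=0$ on both sides, and the morphism $x:\C_U\to\cA[k]$ lifts to $(\tau_{\leq k-1}\cA)[k]$. The lift defines a class $\bar x\in H^1(U,\cH^{k-1}(\cA))$. Cup product is compatible with truncation. So on $U$, for both $\cK$ and $\cK'$, the extension class $x^{(1)}$ is the image of $\bar x$ under the fibrewise cup product. Therefore $\phi$ commutes with $x^{(1)}$ on $U$.

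An extension of two intermediate extensions is again an intermediate extension. It therefore splits if it splits on $U$, and so restriction to $U$ is injective on ${\rm Ext}^1(\cP'_i,\cP_{i+k-1})$. We conclude that $\phi$ commutes with $x^{(1)}$ everywhere.

It remains to remove the poles. Trivialize $D$ along $S$, and define
$$\mu:M^D\to\C,\qquad (E,\varphi)\mapsto\sum_{y\in S}\tr\varphi_y^2 .$$
This function is $\Gamma$-invariant and factors through $h$. The evaluation map $M^D\to[\mathfrak{sl}_n/PGL_n]^S$ is smooth. Indeed, its obstruction space is $\mathbb H^2$ of $[\End_0E(-S)\to\End_0E\otimes K_C]$, which is dual to the space of trace-free endomorphisms of the stable pair $(E,\varphi)$. So $\mu$ is a Morse--Bott function with critical locus $M$. Its Hessian is a multiple of the trace form on $\bigoplus_{y\in S}\End_0\cE_y$. Likewise, $\mu|_{M^D_\gamma}$ is a Morse--Bott function with critical locus $M_\gamma$, and its Hessian is the restriction of this form to the $\gamma$-invariant subbundle.

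In either case, the sheaf of vanishing cycles is a shift of the orientation local system of the Hessian. That system is a tensor product of four local systems with monodromy $\pm1$, one for each $y\in S$. Moving $y$ along a path in $C$ shows that they are $\Gamma$-equivariantly isomorphic. Their product is therefore equivariantly trivial.

The vanishing cycle functor, suitably normalized, is exact for the perverse $t$-structure. It commutes with proper direct image, and with multiplication by cohomology classes. Up to one common shift, it takes $\cK$ and $\cK'$ to
$$(Rh_*\C_M)_\kappa\qquad\mbox{and}\qquad(Rh_{\gamma*}\C_{M_\gamma})_\kappa[-c_\gamma].$$
Apply it to $\phi$, and take hypercohomology. The operators induced on $\Gr^P$ by the classes (\ref{low}) come from $\theta^{(0)}$, $\psi_2(\alpha)^{(1)}$ and $\psi_3(1)^{(1)}$, so they are preserved. The perverse index is shifted by $N-N_\gamma=c_\gamma/2$.\eop

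\section{Proofs}

We can now combine Propositions \ref{bracket} and \ref{lowlinear}.

\medskip
\noindent{\bf Proof of Theorem \ref{main}:}~~By Lemma \ref{level}, the level identifies $H^*(M)_\kappa$ and $H^*(M_\gamma)_\kappa=T_\kappa$ with their associated graded spaces for $P$, compatibly with the action of $R$. Proposition \ref{lowlinear} thus gives a linear isomorphism
$$\Phi_\gamma:H^*(M_\gamma)_\kappa\longrightarrow H^{*+c_\gamma}(M)_\kappa .$$
It raises the level by $N-N_\gamma$, and commutes with the classes (\ref{low}). In particular, it respects the two gradings of Lemma \ref{level}(3) and commutes with $\theta$. Hence it commutes with $\Lambda$.

Let $R_0\subset R$ be the graded subalgebra of elements whose action commutes with $\Phi_\gamma$, and let $x,y\in R_0$ be homogeneous. Then $\Phi_\gamma$ commutes with $[[\Lambda,x],y]$. By Proposition \ref{bracket}(1) and (2), this operator is the action of $\{x,y\}\in R$ on both sides. So $R_0$ is closed under the bracket, and Proposition \ref{bracket}(3) gives $R_0=R$.

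Finally, $c_\gamma\geq(g-1)n^2>N$ for every $\gamma\neq0$. A product of two variant classes therefore has degree greater than $2N$. It vanishes, because $M$ is homeomorphic to an affine variety of dimension $2N$.\eop

\noindent{\bf Proof of Theorem \ref{gens}:}~~The space $H^*(C')$ is the direct sum of $\pi^*H^*(C)$ and the span of $B_\gamma$. By Lemma \ref{level} and (\ref{restr}), the classes $\psi'_k(\beta)$ with $1\leq k\leq r$ and $\beta\in B_\gamma$ generate $T$ as an $R$-algebra. They have odd degree, so products of distinct ones generate $T$ as an $R$-module. As we saw in the proof of Lemma \ref{level}, $\Gamma$ acts on each such product by a character. Hence those products which lie in $T_\kappa$ generate $T_\kappa$ over $R$. Both assertions now follow from Theorem \ref{main}.\eop

\noindent{\bf Proof of Corollary \ref{mirror}:}~~The character varieties corresponding to $M^d$ and $M^e$ are Galois conjugate. By comparison with \'etale cohomology, the graded algebras $H^*(M^d)$ and $H^*(M^e)$ are isomorphic.

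Since $j$ is prime to $n$, the elements $\gamma$ and $j\gamma$ have the same fixed locus, and $\kappa(\gamma)^j=\kappa(j\gamma)$. After reindexing, (\ref{orb}) is therefore the graded space which appears in Theorem \ref{main} for $M^e$. In the Chen--Ruan product, the untwisted sector is the algebra $H^*(M^e)^\Gamma$, and it acts on the other sectors by restriction. A product of classes from two twisted sectors has degree greater than $2N$, and by Theorem \ref{main} the space (\ref{orb}) is zero in those degrees. So (\ref{orb}) is the square-zero extension of Theorem \ref{main}, which is $H^*(M^e)$.\eop

\end{document}
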